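\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Hyperbolizing mapping tori]{Hyperbolizing mapping tori of infinite-type surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Thurston's hyperbolization theorem for mapping tori to every homeomorphism of an infinite-type surface whose orbits all meet one compact set. We also show that the theorem fails without this hypothesis, even for the restriction of a pseudo-Anosov map to the complement of a countable set.
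\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected, oriented surface of infinite type. Its genus and its space of ends are arbitrary, and $\partial S$ may be any union of circles. Let $f\colon S\to S$ be an orientation-preserving homeomorphism with mapping torus $M_f$. We call $M_f$ \emph{hyperbolic} if its interior carries a complete hyperbolic metric.

The map $f$ is \emph{atoroidal} if no essential simple closed curve is periodic up to isotopy. It is \emph{cocompact} if some compact subset of $S$ meets every orbit $\{f^n(x)\}_{n\in\Z}$. Endperiodic maps are cocompact. So is the restriction of a homeomorphism of a closed surface to the complement of a horseshoe, or of any other locally maximal Cantor set (see Section~\ref{sec:examples}).

Our first result decides which cocompact maps have hyperbolic mapping tori.

\begin{thm}\label{thm:main}
Let $f$ be a cocompact homeomorphism of an infinite-type surface. Then $M_f$ is hyperbolic if and only if $f$ is atoroidal. In this case, the interior of $M_f$ is obtained from a compact manifold by attaching collars and countably many $1$--handles.
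\end{thm}

One might hope to replace cocompactness with a condition saying that $f$ resembles a pseudo-Anosov map. Our second result shows that even being the restriction of one is not enough.

\begin{thm}\label{thm:counter}
Let $\phi$ be any pseudo-Anosov homeomorphism of a closed surface $\Sigma$ with a finite, possibly empty, set $P$ of marked points. There is a countable compact $\phi$--invariant set $K\subset\Sigma\setminus P$ such that the restriction $f$ of $\phi$ to $S=\Sigma\setminus(K\cup P)$ has the following properties.
\begin{enumerate}
\item No essential curve or proper line is periodic, and $i(f^n(a),b)\to\infty$ as $|n|\to\infty$ for all essential simple closed curves $a,b$.
\item If $P\neq\emptyset$, then $f$ acts loxodromically on the relative arc graph $\A(S,P)$.
\item The group $\pi_1(M_f)$ is not isomorphic to a discrete subgroup of $\mathrm{PSL}_2(\mathbb C)$. In particular, $M_f$ is not hyperbolic.
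\end{enumerate}
\end{thm}

Here $f$ stretches the two measured foliations of a finite-area flat structure on $S$, exactly as in the finite-type case. Linear Anosov maps of the torus are allowed. The set $K$ is the closure of a sequence of periodic orbits, and deleting any nonempty finite collection of these orbits does give a hyperbolic mapping torus, by Thurston's theorem \cite{Th2} (see \cite{FPS} for other Anosov flows).

\smallskip
These results bear on the search for the right notion of a pseudo-Anosov map in infinite type. As Patel--Taylor \cite{PT} recall, there are two characterizations to imitate: acting loxodromically on a graph of curves \cite{MM}, and having a hyperbolic mapping torus \cite{Th2}. They construct endperiodic maps with the first property. Atoroidal endperiodic maps have the second, because their mapping tori are interiors of compact Haken manifolds; see Fenley \cite{Fen}, Field--Kim--Leininger--Loving \cite[Proposition 3.1]{FKLL}, Landry--Minsky--Taylor \cite{LMT}, and the survey \cite{Lov}. Theorem~\ref{thm:main} contains this case, but it allows $S$ to have a Cantor set of ends and $\pi_1(M_f)$ to be infinitely generated. Theorem~\ref{thm:counter} shows that the first property does not imply the second, even for irreducible maps. We do not give a criterion that covers all non-cocompact maps.

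The closest work on manifolds with infinitely generated fundamental group is that of Souto--Stover \cite{SS} and Cremaschi \cite{Cr2}. Cremaschi decides hyperbolicity for manifolds exhausted by compact hyperbolizable pieces whose boundary components are incompressible and of bounded genus. He also constructs a manifold of this kind that is not homotopy equivalent to a hyperbolic one \cite{Cr1}. The exhaustions in Theorem~\ref{thm:main} generally have compressible boundary of unbounded genus.

The idea behind Theorem~\ref{thm:main} is to treat the infinity of $M_f$ as an isolated invariant set of the suspension flow. We adapt the isolating blocks of Conley--Easton \cite{CE} and the Lyapunov functions of Wilson--Yorke \cite{WY}, and show that atoroidality forces the long excursions toward infinity to sweep out $1$--handles. For Theorem~\ref{thm:counter}, we arrange that a power of one closed orbit bounds infinitely many thrice-punctured disks. These are built from polygons and flow bands, following Fried \cite{Fri}.

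\section{Background and setup}\label{sec:background}

A \emph{puncture} is an isolated planar end of $\inte S$, so each boundary circle counts as a puncture. A closed curve is \emph{essential} if it is neither null-homotopic nor homotopic into a puncture. A properly embedded line is \emph{essential} if it does not cut off a half-plane.

We write $M_f=(S\times\R)/\big((x,s+1)\sim(f(x),s)\big)$, with suspension flow $\psi_t(x,s)=(x,s+t)$. Set $G=\pi_1(M_f)$. The fibration induces a homomorphism $\deg\colon G\to\Z$ whose kernel is the free group $F=\pi_1(S)$. The interior of $M_f$ is covered by $\R^3$ and so is irreducible.

A finite orbit $O$ of punctures determines an end of $\inte M_f$ with a neighborhood $T^2\times[0,\infty)$. Any conjugate $\Pi\cong\Z^2$ of its fundamental group is a \emph{cusp subgroup} of $O$. The group $\Pi\cap F$ is generated by a loop around a puncture in $O$, and $\deg(\Pi)=|O|\Z$. An element of $G$ that commutes with a nontrivial $\delta\in\Pi\cap F$ has degree divisible by $|O|$. It therefore differs from an element of $\Pi$ by an element of $F$ commuting with $\delta$. Hence
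\begin{equation}\label{eq:cusp}
\Pi\text{ is the centralizer in $G$ of each nontrivial element of }\Pi\cap F.
\end{equation}

\begin{lem}\label{lem:atoroidal}
If $M_f$ is hyperbolic, then $f$ is atoroidal. If $f$ is atoroidal, then each element of nonzero degree has cyclic or trivial centralizer in $F$, and each $\Z^2$ subgroup of $G$ lies in a cusp subgroup.
\end{lem}

\begin{proof}
Suppose that $f^k$ preserves an oriented essential simple closed curve $c$ up to isotopy. A lift of $f^k$ to the annular cover of $c$ has a two-ended mapping torus $M'$, which covers $\inte M_f$ and has fundamental group $\Z^2$. A closed curve $d$ with $i(c,d)>0$ lifts to a proper line joining the two ends of $M'$. If $M_f$ were hyperbolic, one of these ends would be a cusp. This is impossible, as the injectivity radius is bounded below along lifts of $d$.

Now let $f$ be atoroidal. If $1\ne\delta\in F$ commutes with an element of nonzero degree, then its free homotopy class is periodic. Were $\delta$ essential, it would either be a power of an essential simple curve or fill a compact subsurface. Since $S$ has infinite type, that subsurface would have an essential boundary component. Either case gives a periodic essential simple curve. So $\delta$ is parabolic in a complete hyperbolic metric on $\inte S$ with cusps at the punctures. A Fuchsian group whose nontrivial elements are all parabolic is cyclic, which proves the statement on centralizers. Finally, a $\Z^2$ subgroup contains both a nontrivial $\delta\in F$ and an element of nonzero degree. Then $\delta$ winds around a periodic puncture, and eq.~\ref{eq:cusp} applies.
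\end{proof}

For a pseudo-Anosov map $\phi$ of $(\Sigma,P)$, we use the singular flat structure in which $\phi$ has derivative $\pm\diag(\lambda,\lambda^{-1})$ with $\lambda>1$; see \cite{FLP}. Points that are neither singular nor marked are \emph{regular}. For a finite set $P$ of punctures of $S$, the vertices of the \emph{relative arc graph} $\A(S,P)$ are the isotopy classes of essential simple arcs with both ends in $P$, and edges record disjointness. This graph is connected \cite{AFP}. A map $f$ acts \emph{loxodromically} if $d(\alpha,f^n(\alpha))$ grows linearly in $n$.

\section{Tools from Kleinian groups}\label{sec:tools}

We need one way to build hyperbolic structures and one way to rule them out.

\subsection{Attaching infinitely many handles}
We use Thurston's hyperbolization theorem for Haken manifolds in the following form \cite{Mor,Kap}. Let $C$ be a compact, orientable, irreducible $3$--manifold with nonempty boundary. Suppose that $\pi_1(C)$ is not virtually abelian and that each of its $\Z^2$ subgroups is conjugate into the group of a boundary torus. Then there is a geometrically finite Kleinian group $\Gamma$, with domain of discontinuity $\Omega$, such that $(\HH^3\cup\Omega)/\Gamma$ is homeomorphic to $C$ minus its boundary tori.

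A \emph{handle exhaustion} of an open $3$--manifold is an exhaustion by compact submanifolds $C_k\subset\inte C_{k+1}$ such that $C_{k+1}\setminus\inte C_k$ is a collar $\partial C_k\times[0,1]$ with at most one $1$--handle attached to $\partial C_k\times\{1\}$. The next proposition combines Thurston's theorem with the classical Klein combination \cite{Mas}.

\begin{prop}\label{prop:handles}
Let $M$ be a connected, orientable, irreducible open $3$--manifold with a handle exhaustion. Suppose that $\pi_1(M)$ contains a nonabelian free group, and that each $\Z^2$ subgroup is conjugate into the group of an end neighborhood $T^2\times[0,\infty)$. Then $M$ has a complete hyperbolic metric.
\end{prop}

\begin{proof}
The numbers of components of $C_k$ and of $\partial C_k$ do not increase with $k$. After discarding finitely many terms, we may assume that $C=C_0$ is connected, that $\pi_1(C)$ contains a nonabelian free group, and that no handle joins distinct boundary components. The components of $\partial C_k$ then correspond to those of $\partial C$. Discarding more terms, we may assume that each component of $\partial C$ that ever receives a handle has genus at least $2$. Note that $\pi_1(C)$ is a free factor of $\pi_1(M)$.

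No component of $M\setminus C$ is relatively compact, so a ball bounded by a sphere in $C$ lies in $C$. Thus $C$ is irreducible. Let $\Z^2\cong\Pi\le\pi_1(C)$. By hypothesis, $\Pi$ is conjugate into the group of an incompressible torus lying in a component $V$ of $M\setminus\inte C$. The group $\pi_1(V)$ is the free product of $\pi_1(\partial V)$ and a free group. So $\partial V$ is a torus, and $\Pi$ is conjugate in $\pi_1(M)$ into its group. Free factors are malnormal, so the conjugating element lies in $\pi_1(C)$. Thurston's theorem now provides a group $\Gamma$ for $C$.

Let $R$ be a component of $\partial C$ that receives $n_R>0$ handles, where $n_R\le\infty$. Choose a half-space $H$ that embeds in $\HH^3/\Gamma$ and abuts $R$, taking these disjoint for different $R$. View $H$ as a half-ball about the origin in the upper half-space model. Inside it choose $n_R$ pairs of half-balls $B_j,B_j'$ of strictly decreasing radii $\rho_j$, converging to the origin if $n_R=\infty$. We take them at hyperbolic distance at least $1$ from each other and from the complement of $H$. Delete their interiors, and glue the plane bounding $B_j$ to the plane bounding $B'_j$ by the Euclidean reflection that exchanges them. Doing this for each $R$ gives an oriented hyperbolic manifold $M'$. It is complete because the glued planes have disjoint collars of definite width.

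The gluings preserve Euclidean height, which we extend from a neighborhood of the half-balls to a collar coordinate for $R$. Truncating this end of $M'$ at a height $\epsilon\notin\{\rho_j\}$ leaves one $1$--handle on $R$ for each $j$ with $\rho_j>\epsilon$. We can choose $\epsilon$ separately for each $R$, and the remaining ends are products. So $M'$ has a handle exhaustion $(C'_k)$ with $C'_0\cong C$ whose handles appear at the same stages, and on the same boundary components, as those of $(C_k)$. Up to homeomorphism fixing the inner boundary, there is only one way to attach an orientable $1$--handle to a given component of a collar. Hence the homeomorphism $C_0\to C_0'$ extends inductively to homeomorphisms $C_k\to C_k'$, and $M\cong M'$.
\end{proof}

\subsection{An obstruction to discreteness}
Let $\Sigma_{0,4}$ be the four-holed sphere, with boundary loops $\gamma_0,\dots,\gamma_3$. Fix a torsion-free Kleinian group $\Gamma$, a nontrivial $w\in\Gamma$, and $p\ge1$. Call a homomorphism $\rho\colon\pi_1(\Sigma_{0,4})\to\Gamma$ \emph{admissible} if
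\begin{itemize}
\item $\rho(\gamma_0)$ is conjugate to $w^p$, and
\item $\rho(\gamma_1),\rho(\gamma_2),\rho(\gamma_3)$ are parabolic, with fixed points in three distinct $\Gamma$--orbits, none of which contains a fixed point of $w$.
\end{itemize}
The following area argument is in the spirit of the $6$--theorem of Agol and Lackenby \cite{Ag,Lac}.

\begin{prop}\label{prop:obstruction}
There is a universal $p_0$ with the following property. If $p\ge p_0$, then there is a finite set of conjugacy classes in $\Gamma$, depending only on $w$ and $p$, such that every admissible $\rho$ sends at least one of $\gamma_1,\gamma_2,\gamma_3$ into this set.
\end{prop}

\begin{proof}
Let $L\ge0$ be the translation length of $w^p$. Ideally triangulate $\inte\Sigma_{0,4}$ as the boundary of a tetrahedron. Send the ideal vertices of the universal cover to the fixed points of the corresponding elements of $\Gamma$, using attracting fixed points for loxodromics. By admissibility, the ends of each edge have distinct images. Straightening the triangles gives a pleated surface \cite[Chapter 8]{Th1}. That is, we obtain a hyperbolic structure $X$ of area $4\pi$ and a $\rho$--equivariant $1$--Lipschitz map $\widetilde X\to\HH^3$. The surface $X$ has cusps at $\gamma_1,\gamma_2,\gamma_3$. At $\gamma_0$ it has a geodesic boundary of length $L$ if $L>0$, and a cusp if $L=0$.

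Let $c$ be this boundary geodesic, or the horocycle of length $1$ around this cusp. As long as it is embedded, the collar of width $r$ on the inner side of $c$ has area $L\sinh r$ or $e^r-1$, respectively. So there is an essential simple arc from $c$ to itself whose length is bounded in terms of $L$. This arc separates one of the other three cusps from the remaining two. Closing it up along $c$ gives a loop $\gamma$ conjugate to $\gamma_i$ for some $i\ge1$. After conjugating $\rho$, we obtain a point $x\in\HH^3$ and a constant $B=B(L)$ with
\[
d(x,w^px)\le\operatorname{length}(c)\le B\qquad\text{and}\qquad d(x,\rho(\gamma)x)\le B.
\]

If $L>0$, then $x$ lies on the axis of $w$. Conjugating by a power of $w$ moves $x$ into a fixed compact segment. By discreteness, only finitely many possibilities for $\rho(\gamma)$ remain.

If $L=0$, then $B$ is universal, and $w^p$ moves both $x$ and $\rho(\gamma)x$ by at most $3B$. Since $w$ is parabolic,
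\[
\sinh\big(d(y,w^py)/2\big)=p\sinh\big(d(y,wy)/2\big)\quad\text{for all }y\in\HH^3.
\]
So for $p$ at least a universal $p_0$, both $w$ and $\rho(\gamma)^{-1}w\rho(\gamma)$ move $x$ by less than the Margulis constant. They then have the same fixed point, which is therefore fixed by $\rho(\gamma)$. This contradicts admissibility, so no admissible $\rho$ exists in this case.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $f$ be cocompact and write $M=M_f$. We first compare the flow near infinity with a linear saddle. Choose a continuous, compactly supported $g\colon M\to[0,\infty)$ that is positive somewhere on each flow line. Define continuous functions
\[
h_\pm(x)=\int_0^\infty e^{-t}g(\psi_{\pm t}x)\,dt,\qquad h=\max(h_+,h_-),\qquad E=h_+h_-.
\]
Then $h>0$ everywhere. Outside the compact set $\psi_{[-T,T]}(\operatorname{supp}g)$ we have $h\le e^{-T}\max g$, so $\{h\ge r\}$ is compact for each $r>0$. Rescale $g$ so that $h>1$ on its support. Along any flow segment that misses the support, and in particular near $\{h\le 1\}$, we have
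\begin{equation}\label{eq:saddle}
h_\pm(\psi_tx)=e^{\pm t}h_\pm(x).
\end{equation}

Set
\[
X=\{h_-=1,\ h_+<1\}\qquad\text{and}\qquad X'=\{h_+=1,\ h_-<1\}.
\]
By eq.~\ref{eq:saddle}, each is locally the graph of a continuous function over an open subset of a fiber. So they are surfaces transverse to the flow, with boundary in $\partial M$. For $r<1$ the set $\{E\le r\}$ is compact in each of them. Let $Z\subset X$ and $Z'\subset X'$ be the compact sets on which $E=0$.

An \emph{excursion} is a maximal flow segment in $\{h\le1\}$ on which $E<1$. The function $E$ is constant on each excursion. If $E=0$, the excursion is a proper ray that starts in $Z$ or ends in $Z'$. If $E>0$, it runs from $X$ to $X'$ in time $\log(1/E)$, and $h=\sqrt E$ at its midpoint. The finite excursions define a homeomorphism
\[
\theta\colon X\setminus Z\to X'\setminus Z'
\]
that preserves $E$.

By cocompactness, $\partial M$ has finitely many components. Each is a torus, or a properly embedded annulus on which the flow is a translation. In both cases the finite excursions in it have bounded duration. So there is $r_0\in(0,1)$ such that $E$ takes no value in $(0,r_0)$ on $\partial X$. Fix a compact subsurface $N\subset X\cap\{E<r_0\}$ that is a neighborhood of $Z$. Then $U=N\setminus Z$ misses $\partial M$, and $N'=Z'\cup\theta(U)$ is a compact subsurface of $X'$ that is a neighborhood of $Z'$.

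The sets $Z$ and $Z'$ can be complicated. The next two lemmas show that $U$ is nevertheless simple.

\begin{lem}\label{lem:degree}
Let $D\subset N$ be a disk or annulus that meets $Z$ and has $\partial D\subset U$. Then some loop in $D$ has nonzero degree. The same holds for $N'$, $Z'$ and $\theta(U)$.
\end{lem}

\begin{proof}
Otherwise $D$ lifts to a compact surface $\widetilde D$ in the cyclic cover $S\times\R$. Write $t(x)$ for the $\R$--coordinate of $x\in\widetilde D$. For a large integer $n$, consider the compact set
\[
D_n=\big\{\psi_{n-t(x)}(x): x\in\widetilde D,\ e^{n-t(x)}E(x)\le1\big\}\subset S\times\{n\}.
\]
Since $E$ is bounded below on $\partial D$, the inequality fails on $\partial\widetilde D$. The map $x\mapsto\psi_{n-t(x)}(x)$ is open on the interior of $\widetilde D$. So every frontier point of $D_n$ comes from a point at which equality holds, and hence satisfies $h_+=1$.

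Project $S\times\{n\}$ homeomorphically to the fiber $S\subset M$. The frontier of each $D_n$ then lies in the compact set $S\cap\{h\ge1\}$. Enlarge this set to a compact subsurface $Y$ with no relatively compact complementary component. Each complementary component misses the frontier of $D_n$ and is not contained in $D_n$. Hence $D_n\subset Y$. On the other hand, a point of $D\cap Z$ gives points of $D_n$ at which $h\to0$, a contradiction. Reversing the flow proves the statement for $N'$.
\end{proof}

\begin{lem}\label{lem:disks}
If $f$ is atoroidal, then each component of $U$ has finite type, and all but finitely many are open disks.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:degree}, a disk in $N$ with boundary in $U$ lies in $U$. So each component of $U$ is exhausted by compact subsurfaces that are incompressible in $N$. The total Euler characteristic of disjoint incompressible subsurfaces of $N$ is bounded below. It follows that each component has finite type, and that all but finitely many are open disks or open annuli.

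Suppose that infinitely many are open annuli. Their cores bound no disks in $N$, and the $\theta$--images of the cores bound no disks in $N'$. Disjoint curves of this kind on a compact surface fall into finitely many parallel classes. So there are three annuli $U_1,U_2,U_3$ whose cores $c_i$ are mutually parallel in $N$, and such that the curves $\theta(c_i)$ are mutually parallel in $N'$. The annulus between $c_1$ and $c_2$ meets $Z$, so Lemma~\ref{lem:degree} gives $\deg(c_1)\neq0$. Orient all six curves to have positive degree. The parallelisms and $\theta$ then respect orientations.

For $k=2,3$, move $c_1$ to $c_k$ in $N$, flow to $\theta(c_k)$, move to $\theta(c_1)$ in $N'$, and flow back to $c_1$. Under this homotopy from $c_1$ to itself, the basepoint traces a loop $d_k$ that commutes with $c_1$ in $G$.

The midpoints of the excursions starting in $U_i$ form an open annulus that is transverse to the flow and disjoint from $X\cup X'$. It is properly embedded in $M$, because $E\to0$ at both ends of $U_i$. Intersection with it defines a class $\eta_i\in H^1(M;\Z)$. For $i,k\in\{2,3\}$ we have $\eta_i(c_1)=0$ and $\eta_i(d_k)=\delta_{ik}$. Hence $(\deg,\eta_2,\eta_3)$ maps the centralizer of $c_1$ onto a subgroup of $\Z^3$ of rank $3$. But Lemma~\ref{lem:atoroidal} shows that this centralizer is generated by two elements.
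\end{proof}

We can now read off the topology of $M$ near infinity.

\begin{lem}\label{lem:exhaustion}
If $f$ is atoroidal, then $\inte M$ has a handle exhaustion.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:disks}, we can exhaust $U$ by compact subsurfaces $V_0\subset V_1\subset\cdots$ as follows. The surface $V_0$ contains a neighborhood in $N$ of the frontier of $N$, and a compact core of each component of $U$ that is not an open disk. We obtain $V_{k+1}$ from $V_k$ by adding a collar along its frontier in $U$, together with at most one disjoint closed disk.

Let $N_k$ be the closure of $N\setminus V_k$, and let $N_k'=Z'\cup\theta(N_k\setminus Z)$. These compact subsurfaces are neighborhoods of $Z$ and $Z'$, and they shrink to $Z$ and $Z'$. So we can choose a strictly decreasing sequence $r_k\to0$ with $r_0$ now denoting its first term, such that $r_k<1$ and $E<r_k^2$ on $N_k$. Let $W_k$ be the set of points with $h\le r_k$ on the excursions that start in $N_k$ or end in $N'_k$. Each of these excursions meets $W_k$ in a nondegenerate interval. Hence $W_k$ is a submanifold, closed in $M$, whose frontier consists of
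\begin{itemize}
\item a copy of $N_k$ in $\{h_-=r_k\}$,
\item a copy of $N_k'$ in $\{h_+=r_k\}$, and
\item flow annuli joining the frontier circles of these two copies.
\end{itemize}
The function $E$ is bounded below on $X\setminus N_k$, and $E\le h^2$. So $W_k$ contains all points at which $h$ is sufficiently small. Moreover, $W_k$ is a neighborhood of $W_{k+1}$, and $\bigcap_kW_k=\emptyset$. The closures $C_k$ of the sets $M\setminus W_k$ therefore form a compact exhaustion of $M$.

We pass from $C_k$ to $C_{k+1}$ in two steps. First add the flow intervals of $W_k$ that lie over the closure of $V_{k+1}\setminus V_k$. Over the collar, this thickens the flow annuli. Over the new disk $\Delta$, if there is one, it adds a copy of $\Delta\times[0,1]$ that meets $C_k$ exactly in $\Delta\times\{0,1\}$. This is a $1$--handle. Next lower $r_k$ to $r_{k+1}$, which thickens the copies of $N_{k+1}$ and $N'_{k+1}$. Thus $C_{k+1}$ is a regular neighborhood of the union of $C_k$ with the core of at most one $1$--handle. Deleting from $C_k$ an open collar of $\partial M$, of width decreasing to $0$, gives a handle exhaustion of $\inte M$.
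\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M_f$ is hyperbolic, then $f$ is atoroidal by Lemma~\ref{lem:atoroidal}. Conversely, let $f$ be atoroidal. The manifold $\inte M_f$ is irreducible, and it has a handle exhaustion by Lemma~\ref{lem:exhaustion}. Its fundamental group contains $F$, and its $\Z^2$ subgroups lie in cusp subgroups by Lemma~\ref{lem:atoroidal}. Proposition~\ref{prop:handles} gives the hyperbolic metric.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}

Fix $\phi$, $\Sigma$ and $P$ as in the theorem. We need two lemmas. The first shows that items (1) and (2) depend very little on the choice of $K$. Its second half uses the balance times of Masur--Minsky \cite{MM}.

\begin{lem}\label{lem:dynamics}
Let $K\subset\Sigma\setminus P$ be a countably infinite compact invariant set in which periodic points are dense. Then items (1) and (2) of Theorem~\ref{thm:counter} hold.
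\end{lem}

\begin{proof}
For a finite invariant set $K_0\subset K$, the map $\phi$ is pseudo-Anosov on $S_0=\Sigma\setminus(K_0\cup P)$. By density of periodic points, any finite collection of essential curves in $S$ remains essential in $S_0$ once $K_0$ is large enough. The same holds for essential lines whose ends converge to periodic points, and this includes all periodic essential lines. Intersection numbers in $S$ are at least those in $S_0$. So item (1) follows from the corresponding facts in $S_0$.

For item (2), call a straight segment \emph{initial} if it starts in $P$, has only regular points in its interior, and ends at a point of $K$ or a nonregular point. Initial segments have length at least some $\epsilon>0$, and $\phi$ permutes them. Let $x(\sigma)$ and $y(\sigma)$ be the horizontal and vertical lengths of such a segment $\sigma$. Applying powers of $\phi$ shows that $x(\sigma)y(\sigma)\ge\epsilon^2/(2\lambda)$. Set
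\[
b(\sigma)=\tfrac12\log_\lambda\big(x(\sigma)/y(\sigma)\big),\qquad\text{so that}\qquad b(\phi(\sigma))=b(\sigma)+1.
\]
If $b(\sigma)$ is very positive, then $\sigma$ follows a horizontal separatrix from $P$ for a long distance. If it is very negative, then $\sigma$ follows a vertical one. There are finitely many such separatrices, and each horizontal one crosses each vertical one. Translating by powers of $\phi$, we find $D>0$ such that $\sigma$ and $\sigma'$ cross transversely at an interior point whenever $|b(\sigma)-b(\sigma')|>D$.

Let $\alpha_0,\dots,\alpha_d=f^n(\alpha_0)$ be a path in $\A(S,P)$. Orient these arcs, with $\alpha_d$ oriented as the image of $\alpha_0$. Choose $K_0$ so that they are all essential in $S_0$. Pull each one tight in the metric completion of the universal cover of $S_0$, and let $\sigma_i$ be the first segment of the resulting flat geodesic. Each $\sigma_i$ is initial, and $\sigma_d=\phi^n(\sigma_0)$. The geodesics of disjoint arcs do not cross transversely, since such a crossing links the endpoints of two lifts. Hence $n=b(\sigma_d)-b(\sigma_0)\le Dd$, which proves item (2).
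\end{proof}

The second lemma is the main construction; see Figure~\ref{fig:hexagons}.

\begin{lem}\label{lem:hexagons}
Let $p\ge1$. There are a regular periodic point $u$ of period $q$, a countable compact invariant set $K$ of regular points, integers $n_j\to\infty$, and Euclidean hexagons $Q_j\subset\Sigma$ such that the following hold. Write the vertices of $Q_j$ in cyclic order as $u,z_1,\dots,z_5$.
\begin{enumerate}
\item[(a)] The map $\phi^{pq}$ takes the side $[u,z_1]$ to $[u,z_5]$. The map $\phi^{n_j}$ takes $[z_5,z_4]$ to $[z_1,z_2]$, and takes $[z_2,z_3]$ to $[z_4,z_3]$. In each case the order of the endpoints is respected.
\item[(b)] The orbits of $z_1,z_2,z_3$ are distinct, have periods $n_j+pq$, $2n_j$ and $n_j$, and are isolated in $K$. The union of these orbits over all $j$ is dense in $K$.
\item[(c)] $Q_j\cap(K\cup P)=\{z_1,\dots,z_5\}$.
\end{enumerate}
\end{lem}

\begin{figure}[h]
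\begin{tikzpicture}[scale=0.9]
\filldraw[fill=black!10] (0,0)--(0.45,2.3)--(-1.6,2.3)--(-1.6,-1.9)--(1.8,-1.9)--(1.8,0.575)--cycle;
\draw[dashed] (0,0)--(0.55,1.9)--(-2,1.9)--(-2,-1.5)--(2.2,-1.5)--(2.2,0.475)--cycle;
\foreach \x/\y in {0.45/2.3,-1.6/2.3,-1.6/-1.9,1.8/-1.9,1.8/0.575,0.55/1.9,-2/1.9,-2/-1.5,2.2/-1.5,2.2/0.475}
  \fill (\x,\y) circle (1.5pt);
\node[below left] at (0,0) {$u$};
\node[above] at (0.45,2.3) {$z_1$};
\node[above] at (-1.6,2.3) {$z_2$};
\node[below] at (-1.6,-1.9) {$z_3$};
\node[below] at (1.8,-1.9) {$z_4$};
\node[above] at (1.8,0.575) {$z_5$};
\end{tikzpicture}
\caption{The hexagon $Q_j$ (shaded) and a later hexagon $Q_k$ (dashed), which is wider and shorter. Apart from $u$, neither contains a vertex of the other.}\label{fig:hexagons}
\end{figure}

\begin{proof}
We first choose a regular periodic point $u$ whose first return map $\phi^q$ preserves each of its four separatrices. To see that one exists, take a Markov partition \cite{FLP}. In its transition graph take distinct cycles $a,b$ that visit a given vertex only at their endpoints. The sign of the derivative is multiplicative along cycles, so the primitive cycles $a^{2k}b^2$ have positive sign. The coding is finite-to-one, and only finitely many periodic orbits are nonregular or meet the boundary of a rectangle. So for large $k$ this cycle codes a suitable point. Choose flat coordinates $(x,y)$ centered at $u$, in which $\phi^q=\diag(\mu,\mu^{-1})$ with $\mu=\lambda^q$.

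\smallskip
\emph{A rectangle around $u$.}
Let $v$ be a regular periodic point outside the orbit of $u$. Let $\phi^m$ fix $u$, $v$ and all of their separatrices. By iterating $\phi^m$, a flat chart at $v$ extends to a local isometry $\iota$ from a region $\{|xy|<\eta\}\subset\R^2$ to $\Sigma$, satisfying
\[
\iota\circ\diag(\lambda^m,\lambda^{-m})=\phi^m\circ\iota.
\]
We take the charts at $u$ and $v$ from one component of the orientation double cover of the foliations. The separatrices of the lift of $v$ are dense in that component. So there are points
\[
A_i=(\alpha_i,0)=\iota(0,a_i)\qquad\text{and}\qquad B_i=(0,\beta_i)=\iota(-b_i,0)\qquad(i=1,2)
\]
near which the two charts differ by translations, where $\alpha_i,\beta_i,a_i,b_i$ are all positive for $i=1$ and all negative for $i=2$.

The orbits of these four points accumulate only on the orbits of $u$ and $v$. Hence we can choose a small box $B=[-\epsilon,\epsilon]^2$ of regular points about $u$ that meets these four orbits only in points $\phi^{-lq}(A_i)$ and $\phi^{lq}(B_i)$ with $l\ge0$. We also take $B$ disjoint from the orbit of $v$, and from $\phi^k(B)$ for $0<k<q$. Now replace each $A_i$ with a high backward iterate under $\phi^m$, and each $B_i$ with a high forward iterate. We then have
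\[
|\alpha_i|,|\beta_i|<\epsilon/2\qquad\text{and}\qquad|a_i|,|b_i|\ge2\epsilon.
\]
Let $R=[\alpha_2,\alpha_1]\times[\beta_2,\beta_1]$.

\begin{claim}\label{claim:avoid}
The images of the vertical sides of $R$ under $\phi^k$, and of the horizontal sides under $\phi^{-k}$, stay a definite distance from $R$ for $k\ge1$.
\end{claim}

\begin{proof}[Proof of claim]
Let $z$ lie on the vertical side through $A_i$. A vertical segment of length less than $\epsilon/2$ joins $\phi^k(z)$ to $\phi^k(A_i)$. If $\phi^k(z)\in R$, then $\phi^k(A_i)$ is a point of $B$ with first coordinate in $[\alpha_2,\alpha_1]$. But the forward iterates of $A_i$ that lie in $B$ have the form $(\mu^l\alpha_i,0)$ with $l\ge1$. So the images of this side miss $R$. They converge uniformly to the orbit of $v$, which gives a definite distance. The horizontal sides are handled symmetrically.
\end{proof}

Fix a neighborhood $R^+\subset B$ of $R$ that is still a definite distance from all these images.

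\smallskip
\emph{The hexagons.}
Let $n$ be a large multiple of $m$. Set $T=\lambda^n$ and
\[
g_i(x,y)=\big(T(x-\alpha_i)+b_i,\ \beta_i+(y+a_i)/T\big).
\]
The set $B\cap g_i^{-1}(B)$ is a thin vertical rectangle near $A_i$, and its image is a thin horizontal rectangle near $B_i$. Computing in the chart $\iota$ shows that $\phi^n=g_i$ on this set. Let $\kappa=\mu^p$, and define points $z_i=(x_i,y_i)$ by
\begin{equation}\label{eq:vertices}
z_5=(\kappa x_1,y_1/\kappa),\quad g_1(z_5)=z_1,\quad g_1(z_4)=z_2,\quad g_2(z_2)=z_4,\quad g_2(z_3)=z_3.
\end{equation}
The relation $g_i(x,y)=(x',y')$ can be written as
\begin{equation}\label{eq:cross}
x=\alpha_i+(x'-b_i)/T,\qquad y'=\beta_i+(y+a_i)/T.
\end{equation}
So for large $T$, eq.~\ref{eq:vertices} has a unique solution. It lies within $O(1/T)$ of
\begin{gather*}
z_1^\infty=(\alpha_1/\kappa,\beta_1),\qquad z_2^\infty=(\alpha_2,\beta_1),\qquad z_3^\infty=(\alpha_2,\beta_2),\\
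z_4^\infty=(\alpha_1,\beta_2),\qquad z_5^\infty=(\alpha_1,\beta_1/\kappa).
\end{gather*}
Since $|a_i|,|b_i|\ge2\epsilon$, eq.~\ref{eq:cross} also gives a constant $C>1$ such that the eight numbers
\begin{equation}\label{eq:eight}
\begin{gathered}
x_2-\alpha_2,\quad x_3-\alpha_2,\quad\alpha_1-x_4,\quad\alpha_1-x_5,\\
y_1-\beta_1,\quad y_2-\beta_1,\quad\beta_2-y_3,\quad\beta_2-y_4
\end{gathered}
\end{equation}
all lie in $[1/(CT),\,C/T]$.

Choose multiples $n_1<n_2<\cdots$ of $m$ with $n_1$ large and $\lambda^{n_{j+1}-n_j}>C^2$. Let $z_i^j$ be the solution for $n=n_j$. Let $Q_j\subset R^+$ be the hexagon with vertices $u,z_1^j,\dots,z_5^j$. Item (a) follows from eq.~\ref{eq:vertices}, because the maps involved are affine on convex sets containing the relevant sides.

\smallskip
\emph{The set $K$.}
Let $O_j$ be the union of the orbits of the points $z_i^j$, and let $K$ be the closure of $\bigcup_jO_j$. Consider one of the four orbit segments of length $n_j$ in eq.~\ref{eq:vertices}, running from $z_i^j$ to $z_{i'}^j$. The maps $\phi^{\pm1}$ are $\lambda$--Lipschitz. So the first half of the segment is within $O(\lambda^{-n_j/2})$ of the forward orbit of $z_i^\infty$, and the second half is within $O(\lambda^{-n_j/2})$ of the backward orbit of $z_{i'}^\infty$. The point $z_i^\infty$ lies on a vertical side of $R$, and $z_{i'}^\infty$ lies on a horizontal side.

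This has two consequences. First, the sets $O_j$ converge to the compact set $K_\infty$ consisting of the orbit of $v$ and the orbits of the $z_i^\infty$, which are homoclinic to it. Thus $K=K_\infty\cup\bigcup_jO_j$ is a countable set of regular points, and each $O_j$ is isolated in $K$. Second, Claim~\ref{claim:avoid} shows that, for $n_1$ large, these orbit segments meet $R^+$ only at their endpoints. Hence
\begin{equation}\label{eq:KR}
K\cap R^+=\big\{z_2^k,\ z_3^k,\ z_4^k,\ \phi^{lq}(z_1^k)\ :\ 1\le k\le\infty,\ 0\le l\le p\big\},
\end{equation}
and item (b) follows.

It remains to check (c). For $j<k\le\infty$, each number in eq.~\ref{eq:eight} for the index $j$ exceeds each such number for the index $k$. In particular, the slope $s_k=y_1^k/x_1^k=\kappa y_1^k/x_5^k$ strictly decreases with $k$. For $n_1$ large we have $s_1<\mu^2s_\infty$. The hexagon $Q_j$ misses its \emph{notch}, by which we mean the part of the open first quadrant with slopes in $(s_j/\kappa^2,s_j)$. We now go through the points in eq.~\ref{eq:KR}.
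\begin{itemize}
\item For $0<l<p$ and any $k$, the point $\phi^{lq}(z_1^k)$ has slope $s_k/\mu^{2l}$. It lies in the notch.
\item For $k>j$, the points $z_2^k,\dots,z_5^k$ lie strictly to the left or right of $Q_j$. The point $z_1^k$ has slope $s_k<s_j$ and lies in the notch.
\item For $k<j$, the points $z_1^k,\dots,z_4^k$ lie strictly above or below $Q_j$. The point $z_5^k$ has slope $s_k/\kappa^2>s_j/\kappa^2$ and lies in the notch.
\end{itemize}
Only $z_1^j,\dots,z_5^j$ remain. Since $B$ misses $P$, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Apply Lemma~\ref{lem:hexagons} with $p=p_0$ from Proposition~\ref{prop:obstruction}. Items (1) and (2) follow from Lemma~\ref{lem:dynamics}. By (c), the point $u$ lies in $S$. Let $w\in G$ be its closed orbit, so that $\deg(w)=q$.

By (c), the hexagon $Q_j$ minus $z_1,\dots,z_5$ lies in the fiber $S\subset M_f$. Attach three bands to it, obtained by flowing $[u,z_1]$ for time $pq$ and flowing $[z_5,z_4]$ and $[z_2,z_3]$ for time $n_j$. By (a), these bands pair the sides of the hexagon as if it were folded along the diagonal from $u$ to $z_3$. The result is a thrice-punctured disk mapping into $M_f$, and so we obtain a homomorphism
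\[
\rho_j\colon\pi_1(\Sigma_{0,4})\to G.
\]
The boundary of the disk represents $w^p$. Its three ends converge to the deleted closed orbits through $z_1$, $z_2$ and $z_3$. By (b), the elements $\rho_j(\gamma_1),\rho_j(\gamma_2),\rho_j(\gamma_3)$ lie in cusp subgroups of three distinct orbits of punctures. Their degrees are $\pm(n_j+pq)$, $\pm2n_j$ and $\pm n_j$.

Suppose that the torsion-free group $G$ is realized as a Kleinian group. Each cusp subgroup $\Pi$ is then parabolic. The stabilizer of its fixed point is abelian, and so equals $\Pi$ by eq.~\ref{eq:cusp}. Cusp subgroups of distinct orbits of punctures are not conjugate. If $n_j>q$, then none of the three above contains a conjugate of $w$, by comparing degrees. So $\rho_j$ is admissible for all large $j$. Proposition~\ref{prop:obstruction} now bounds the absolute value of one of the three degrees independently of $j$. This contradicts $n_j\to\infty$ and proves item (3).
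\end{proof}

\section{Examples}\label{sec:examples}

We finish with two families of cocompact maps. More can be obtained from either by composing with a compactly supported homeomorphism $g$, since an orbit of $fg$ that misses the support of $g$ is an orbit of $f$.

\subsection{Endperiodic maps}
Let $S$ have finitely many ends and let $t$ be endperiodic, as in \cite{PT}. Infinitely many boundary circles are allowed. Some power $t^p$ fixes every end, and each end $e$ has an open neighborhood $U_e$ containing no full orbit of $t^p$. Shrink these neighborhoods so that they are disjoint and $t^{\pm p}(U_e)$ misses $U_{e'}$ for $e'\ne e$. Then every orbit meets the compact set $S\setminus\bigcup_eU_e$. So $t$ is cocompact, and Theorem~\ref{thm:main} recovers the hyperbolization of atoroidal endperiodic maps.

\subsection{Locally maximal invariant sets}
Let $\phi$ be any orientation-preserving homeomorphism of a closed surface $\Sigma$. Let $K$ be an infinite, compact, totally disconnected invariant set. Recall that $K$ is \emph{locally maximal} if $K=\bigcap_{n\in\Z}\phi^n(V)$ for some open neighborhood $V$. This says exactly that $\phi$ is cocompact on $\Sigma\setminus K$, so Theorem~\ref{thm:main} applies. For pseudo-Anosov maps, atoroidality is automatic.

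\begin{cor}\label{cor:pA}
Let $\phi$ be pseudo-Anosov on $(\Sigma,P)$, and let $K\supset P$ be an infinite, compact, totally disconnected invariant set. Suppose that either $K$ or its set $K'$ of accumulation points is locally maximal. Then the mapping torus of $\phi|_{\Sigma\setminus K}$ is hyperbolic.
\end{cor}

\begin{proof}
In the first case the restriction is cocompact. In the second, blow up each point of $K\setminus K'$ to its circle of directions. This gives a surface with boundary whose interior is $\Sigma\setminus K$, and $\phi$ extends to a cocompact homeomorphism of it.

For a simple closed curve $c$, consider the infima of its horizontal and of its vertical length over its homotopy class in $\Sigma\setminus K$. The map $\phi$ multiplies these by $\lambda^{\pm1}$, so both vanish if $c$ is periodic. If $c$ is essential, then it is essential in $\Sigma\setminus K_0$ for some finite set with $P\subset K_0\subset K$. The two foliations fill that surface, so one of the infima is positive. Hence the restriction is atoroidal, and Theorem~\ref{thm:main} applies.
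\end{proof}

For example, $K$ can be the union of $P$ with a horseshoe of regular points. The fundamental group of the mapping torus is then infinitely generated. Indeed, $H_1(\Sigma\setminus K)$ contains $C(K,\Z)/\Z$ with quotient of finite rank, and the coinvariants of $C(K,\Z)$ have infinite rank because $K$ contains infinitely many periodic orbits.

Finally, finite invariant sets of a pseudo-Anosov map are locally maximal. So Corollary~\ref{cor:pA} gives a hyperbolic mapping torus whenever $K'$ is finite. For the set built in Lemma~\ref{lem:hexagons}, $K'$ consists of one periodic orbit and four homoclinic orbits, and $K''$ is finite. The examples of Theorem~\ref{thm:counter} therefore have the least possible Cantor--Bendixson rank.

\end{document}
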